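\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\c}{\mathbf{c}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\0}{\mathbf{0}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\Maj}{\mathfrak{M}}
\newcommand{\mnr}{\mathfrak{m}}
\newcommand{\Sing}{\mathfrak{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Dbad}{\Delta_{\mathrm{bad}}}

\begin{document}

\title[A power saving on a quadric bundle]{A power saving for rational points on a quadric bundle in $\PP^3\times\PP^3$}
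\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Outside a thin set, the hypersurface
$$x_1y_1^2+\dots+x_4y_4^2=0$$
in $\PP^3\times\PP^3$ is shown to have $cB\log B+c_1B+O_\ve(B^{11/12+\ve})$ rational points of anticanonical height at most $B$. The leading term was found by Browning and Heath-Brown, with no explicit error term. An equally precise formula is proved on a Zariski open subset, where the thin set increases the leading constant.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the error term in Manin's conjecture for the smooth hypersurface $V\subset\PP^3\times\PP^3$ with equation
\[F(\x;\y)=x_1y_1^2+\dots+x_4y_4^2=0.\]
A point of $V(\QQ)$ given by primitive vectors $\x,\y\in\ZZ^4$ has anticanonical height $|\x|^3|\y|^2$, where $|\cdot|$ is the sup-norm. For $\Omega\subset V(\QQ)$ we write $N(\Omega,B)$ for the number of points of $\Omega$ with height at most $B$. Put $\Delta=\Delta(\x)=x_1x_2x_3x_4$, and let $T$ be the thin set on which $\Delta$ is a square, zero included. Browning and Heath-Brown \cite{BHB} proved that $N(V(\QQ)\setminus T,B)\sim cB\log B$, where
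\[c=\frac{\tau_\infty}{4\zeta(3)\zeta(4)},\qquad
\tau_\infty=\int_{\RR}\int_{[-1,1]^8}e(-\theta F(\x;\y))\,\d\x\,\d\y\,\d\theta.\]
This is the prediction of Manin \cite{FMT} and Peyre \cite{Peyre}. They give no rate of convergence, but suggest that a refinement of their method might save a power of $\log B$. We shall save a power of $B$, once a secondary term has been extracted.

\begin{theorem}\label{t:main}
Let $\Omega=V(\QQ)\setminus T$. There is a constant $c_1$, given by \eqref{c1}, such that
\[N(\Omega,B)=cB\log B+c_1B+O_\ve(B^{11/12+\ve})\]
for any $\ve>0$.
\end{theorem}

In particular, the height zeta function of $\Omega$ is meromorphic for $\Re s>11/12$, and its only singularity there is a double pole at $s=1$. We do not claim that $11/12$ is the true exponent. It cannot be replaced by anything less than $2/3$, since the points with $\y=(1,1,1,1)$ and $x_1=p$ make $N(\Omega,B)$ jump by $\gg p^2$ at $B=p^3$, for each large prime $p$. We have not been able to close this gap.

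We can also count the points of $T$ on the smooth fibres of the first projection. Each fibre isomorphic to $\PP^1\times\PP^1$ has $\sim c_xB\log B$ points of height at most $B$. The introduction of \cite{BHB} records the expectation that these contributions may be summed, and our second result confirms this.

\begin{theorem}\label{t:open}
Let $V^\circ\subset V$ be the open set $x_1x_2x_3x_4\ne0$. The series $a=\sum c_x$ over the split fibres converges to a positive number, and there is a constant $c_2$ such that
\[N(V^\circ(\QQ),B)=(c+a)B\log B+c_2B+O_\ve(B^{11/12+\ve}).\]
\end{theorem}

Several related varieties have been studied since \cite{BHB}. Bonolis, Browning and Huang \cite{BBH} established the Manin--Peyre conjecture for a family of quadric bundles in $\PP^1\times\PP^3$, and Wang \cite{Wang} treated the analogue of $V$ with at least seven terms. Browning and Verzobio \cite{BV} gave upper bounds for diagonal hypersurfaces in $\PP^3\times\PP^3$ that are uniform in the coefficients. Zhao \cite{Zhao} obtained a secondary term and a power saving for $x_1y_1^3+\dots+x_7y_7^3=0$. For $V$ itself we know of no earlier error term better than $o(B\log B)$.

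To explain the difficulty, suppose that $|\x|$ and $|\y|$ have sizes $X$ and $Y$. Lattice point counting succeeds when $X^3$ is much larger than $Y^2$, and the circle method on the individual quadrics succeeds when $X^3$ is much smaller. Neither gives an asymptotic formula when $X^3\asymp Y^2$, and \cite{BHB} uses an upper bound there. This range has order $B$ points, so it must be understood before the secondary term can be seen.

We do this by bounding the fourth moment of $\sum_{x,y}e(\alpha xy^2)$ on the minor arcs. When $X^3=Y^2$ the bound is $X^{11/2+\ve}$, against a main term of size $X^6$. We start with $Y\ge X^2$, where the Rankin--Selberg method, applied to a product of four theta functions, gives square-root cancellation. It is important here not to divide by the Dirichlet $L$-function that accompanies the Eisenstein series. We remove it by positivity instead. We then pass to smaller $Y$ by restricting $y$ to multiples of a well chosen prime, a device modelled on Heath-Brown's proof of the quadratic large sieve \cite{HB95}.

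The paper is organised as follows. Some upper bounds are collected in \S\ref{s:upper}. In \S\ref{s:quad} we count points on the quadrics with $|\x|\le B^{5/36}$. This follows \cite[\S4]{BHB}, except that we allow a sharp cut-off and do not discard any fibres. The fourth moment estimate is proved in \S\ref{s:moment}, and is used in \S\ref{s:planes} to handle $|\y|\le B^{7/24}$. The two ranges are joined in \S\ref{s:final}.

\section{Preliminary upper bounds}\label{s:upper}

Throughout the paper $X,Y\ge1$ and $N=XY^2$. We write $f\lesssim g$, or $f=\Ot(g)$, if $f\ll_\ve N^\ve g$ for every $\ve>0$. A quantity is \emph{negligible} if it is $O_j(N^{-j})$ for all $j$. In a summation $n\sim P$ means $P/2<n\le P$. A \emph{bump function} is a fixed smooth function of compact support in $(0,\infty)$, and $\|\cdot\|_p$ is the norm on $L^p(\RR/\ZZ)$. For $\kappa\in\QQ/\ZZ$ let $\kappa^*$ be the least positive integer $r$ such that $r^2\kappa=0$. At most $r^2$ fractions have $\kappa^*=r$. Finally we put
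\[u=u(\theta)=(1+N|\theta|)^{1/2}.\]

The fourth moment in our first lemma is estimated as in \cite[\S2]{BHB}.

\begin{lemma}\label{l:moments}
Let $\mathcal A$ be a set of pairs with $0<|x|\le X$ and $0<|y|\le Y$, and let $S(\alpha)=\sum_{\mathcal A}a_{x,y}e(\alpha xy^2)$ with $|a_{x,y}|\le1$. Then
\[\|S\|_2^2\lesssim\#\mathcal A,\qquad\|S\|_3^3\lesssim X^2Y^{3/2},\qquad\|S\|_4^4\lesssim X^3Y^2.\]
The first bound persists if $S(\alpha)$ is replaced by the largest modulus of a subsum in which $|x|$ and $|y|$ are restricted to intervals.
\end{lemma}

\begin{proof}
The first bound follows from the divisor estimate. Its maximal form follows on writing each interval as a union of $O(\log 2N)$ dyadic blocks. For the third we may take the complete sum with $a_{x,y}=1$. Cauchy's inequality in $x$, applied to $|S|^2$, bounds $\|S\|_4^4$ by $2X$ times the number of solutions of
\[x_1y_1^2-x_2y_2^2=x(y-y')(y+y').\]
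Whether or not the two sides vanish, the divisor estimate gives $\Ot(X^2Y^2)$ solutions. The second bound now follows from Cauchy's inequality.
\end{proof}

For $\Delta(\x)\ne0$ let $n(\x;Y)$ be the number of $\y\in\ZZ^4$ with $|\y|\le Y$ and $F(\x;\y)=0$. H\"older's inequality gives $n(\x;Y)\le\|\sum_{|y|\le Y}e(\alpha y^2)\|_4^4\lesssim Y^2$. There are $\Ot(X^2)$ vectors $|\x|\le X$ for which $\Delta$ is a non-zero square, and so
\begin{equation}\label{squares}
\sum_{|\x|\le X,\ \Delta=\square\ne0}n(\x;Y)\lesssim X^2Y^2.
\end{equation}

We turn next to the Gauss sum $G(b,c;q)=\sum_{y\bmod q}e((by^2+cy)/q)$. It vanishes unless $(b,q)\mid c$, and $|G(b,c;q)|^2\le2q(b,q)$. Given coefficients $|a_x|\le1$ supported on square-free $x\sim X$, and a reduced fraction $\kappa=a/q$, we set
\begin{equation}\label{defA}
A(\kappa)=\sum_xa_xx^{-1/2}\,\frac{G(ax,0;q)}{q}.
\end{equation}

\begin{lemma}\label{l:gauss}
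For any $R>0$ we have
\[\sum_{R<\kappa^*\le N^{20}}|A(\kappa)|^4\lesssim X^2/R+1.\]
\end{lemma}

\begin{proof}
Write $d=(x,q)$, $q=dq'$ and $x=2^jdx'$, with $x'$ odd and $j\le1$. The evaluation of Gauss sums and quadratic reciprocity give $q^{-1}G(ax,0;q)=\epsilon\,q'^{-1/2}(\frac{q'}{x'})$, where $\epsilon\ll1$ depends on $x'$ only modulo $8$. The Jacobi symbol detects the condition $(x',q')=1$. Put $q'=mk^2$ with $m$ square-free, so that $\kappa^*\le dmk$. After applying H\"older's inequality to the sum over $d\mid q$, and summing over $a$, we are left with $O(1)$ sums of the form
\[\sum_{d\le X}\ \sum_{mk>R/d}\frac{d}{mk^2X^2}\,\Big|\sum_{x'\le X/d}b_{d,k}(x')\Big(\frac m{x'}\Big)\Big|^4,\qquad b_{d,k}(x')\ll1.\]
The quadratic large sieve \cite[Cor.~3]{HB95} states that
\[\sum_{m\le M}\mu^2(m)\Big|\sum_{n\le L,\ 2\nmid n}b_n\Big(\frac mn\Big)\Big|^2\ll_\ve(ML)^\ve(M+L)L\max|b_n|^2.\]
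We apply it to the square of the inner sum, with $L=X^2/d^2$. The range $m\sim M$ then contributes
\[\lesssim\sum_{d\le X}\frac{d(M+L)L}{MX^2}\min\Big(1,\frac{dM}R\Big)\le\sum_{d\le X}\Big(\frac1d+\frac{X^2}{d^2R}\Big),\]
which suffices.
\end{proof}

Our last bound concerns the zeros of the dual form $F^*(\c)=\Delta\sum c_i^2/x_i$. Put $h_i=(x_i,c_i)$ and
\[\gamma=\gamma(\x,\c)=\big(h_1h_2h_3h_4/\operatorname{lcm}(h_1,\dots,h_4)\big)^{1/2}.\]

\begin{lemma}\label{l:dual}
Let $2\le k\le4$. Consider the solutions of $F^*(\c)=0$ with $|x_i|\sim X_i\le X$ for all $i$, with $|c_i|\sim C_i$ for $i\le k$, and with $c_i=0$ for $i>k$. The sum of $\gamma(\x,\c)$ over these is
\[\ll_\ve(X\max C_i)^\ve X_1^{1/2}\prod_{2\le i\le k}X_i^{1/2}C_i\prod_{i>k}X_i.\]
\end{lemma}

\begin{proof}
For $i\le k$ write $g_i=(x_i,c_i^2)\sim G_i$, $x_i=g_iv_i$ and $c_i^2=g_iw_i$. Then
\[\gamma^2\le g_2\cdots g_k\prod_{i>k}(x_i,x_1\cdots x_{i-1}).\]
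We ignore divisor functions in what follows. The reduced fractions $w_i/v_i$ have sum zero, so that $v_1\cdots v_k$ is square-full. This leaves $\prod_{i\le k}(X_i/G_i)^{1/2}$ choices for the $v_i$. For $2\le i\le k$ there are $C_i$ choices for $c_i$ and its associated divisor $g_i\mid c_i^2$. The equation now determines $w_1\ne0$. Since $g_1w_1$ is a square there are $G_1^{1/2}$ choices for $g_1$ and $c_1$. Lastly we sum over the $x_i$ with $i>k$, in decreasing order of $i$, obtaining a factor $X_i$ from each.
\end{proof}

\section{The fibration into quadrics}\label{s:quad}

For $\Delta(\x)\ne0$ let
\[S_q(\c)=\sum_{\substack{a\bmod q\\(a,q)=1}}\prod_{i=1}^4G(ax_i,c_i;q),\qquad
\sigma_\infty(\x)=\int_\RR\int_{[-1,1]^4}e(\theta F(\x;\y))\,\d\y\,\d\theta.\]
When $\Delta\ne\square$ we write $\Sing(\x)=\sum_qq^{-4}S_q(\0)$. This section is devoted to the following result.

\begin{theorem}\label{t:quad}
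There are constants $a_\x,b_\x$ such that
\[\sum_{|\x|\le X,\ \Delta\ne0}\big|n(\x;Y_\x)-a_\x Y_\x^2\log Y_\x-b_\x Y_\x^2\big|\lesssim X^{9/2}Y+X^{17/6}Y^{5/3}\]
for any choice of $Y_\x\in[Y,3Y]$. If $\Delta\ne\square$ then $a_\x=0$ and $b_\x=\sigma_\infty(\x)\Sing(\x)$.
\end{theorem}

\subsection{Preliminaries}

We use a version of the $\delta$-method of Duke, Friedlander and Iwaniec \cite{DFI} and Heath-Brown \cite{HB96}. Let $\psi(r)=(2\pi r^2-1)e^{-\pi r^2}$ and $\Psi(r)=\sum_{j\ne0}\psi(jr)$. By Poisson summation
\[\Psi(r)=1-2\pi r^{-3}\sum_{k\in\ZZ}k^2e^{-\pi k^2/r^2}\qquad(r>0),\]
so that $\Psi$ extends to an even Schwartz function with $\Psi(0)=1$. As a radial function on $\RR^2$, $\psi$ has Fourier transform $-\psi$. Its sum over any lattice of determinant $1$ therefore vanishes. We take the lattice of points $(q/Q,Q(q\alpha-a))$ and group its non-zero elements into lines. This gives
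\[\Psi(Q)+\sum_{q\ge1}\sum_{\substack{a\in\ZZ\\(a,q)=1}}\Psi(q/P_{\alpha-a/q})=1,\qquad P_\theta=Q(1+Q^4\theta^2)^{-1/2}.\]
We choose $Q=X^{1/2}Y_\x\asymp N^{1/2}$, so that $P_\theta\asymp Q/u^2$.

Let $W$ be an even smooth function which is $1$ on $[0,\lfloor Y_\x\rfloor]$, decreases to $0$ on the next unit interval and then vanishes, with $W^{(j)}\ll_j1$. Put $J(\beta,\xi)=\int W(y)e(\beta y^2-\xi y)\,\d y$. Inserting our partition of unity into the integral over $\RR/\ZZ$ that counts solutions, and applying Poisson summation, we find that
\begin{equation}\label{delta}
n(\x;Y_\x)=\sum_{\c\in\ZZ^4}\sum_{q\ge1}\frac{S_q(\c)}{q^4}\int_\RR\Psi(q/P_\theta)\prod_{i=1}^4J(\theta x_i,c_i/q)\,\d\theta+O(1).
\end{equation}
The derivative tests give $J(\beta,\xi)\ll\min(Y,|\beta|^{-1/2})$, and $J(\beta,\xi)\ll|\xi|^{-1}$ for $|\xi|\ge16|\beta|Y$. For $q\sim P$ and $0<|x|\le X$ it follows that
\begin{equation}\label{Jbound}
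J(\theta x,c/q)\ll M(x,c)=\min\Big(\frac Q{u|x|^{1/2}},\frac{Pu}{|c|}\Big).
\end{equation}
The same holds with $W(y)y/Y$ in place of $W(y)$. It also holds for the integral $J_0$ formed with the characteristic function of $[-Y_\x,Y_\x]$, and clearly $J-J_0\ll1$. When $\c\ne\0$ we may assume that
\begin{equation}\label{ranges}
Pu^2\le QN^\ve,\qquad|\c|\le Q^2,
\end{equation}
by the decay of $\Psi$ and repeated integration by parts in $J$.

We take the following facts from \cite[Lemmas 4.5--4.8]{BHB}. The sum $S_q(\c)$ is multiplicative in $q$, and $S_q(\c)\ll q^3\prod(q,h_i)^{1/2}$. If $(q,2\Delta)=1$ then $S_q(\c)=(\frac\Delta q)q^2c_q(F^*(\c))$, where $c_q$ is Ramanujan's sum. If $p$ is odd and $p\,\|\,\Delta$ then $S_{p^j}(\0)=0$ for $j\ge1$. Finally,
\begin{equation}\label{generic}
\sum_{q\le P}q^{-3}|S_q(\c)|\lesssim\prod_ih_i^{1/2}\qquad(F^*(\c)\ne0).
\end{equation}

Suppose that $F^*(\c)=0$, and write $q=q_1q_2$ with $(q_1,2\Delta)=1$ and $q_2\mid(2\Delta)^\infty$. Then $q_1^{-3}S_{q_1}(\c)=(\frac\Delta{q_1})\varphi(q_1)/q_1$ and $q_2^{-3}S_{q_2}(\c)\ll\gamma q_2^{1/2}$. There are $O_\ve((XP)^\ve)$ values of $q_2\le P$. Burgess' bound \cite{Burgess} for a non-principal character modulo $k$ is $\sum_{n\le P}\chi(n)\ll_\ve P^{1/2}k^{3/16+\ve}$. On summing over $q_1$, using $\varphi(q_1)/q_1=\sum_{d\mid q_1}\mu(d)/d$, we obtain
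\begin{equation}\label{qsum}
\sum_{q\le P}q^{-3}S_q(\c)=\eta(\c)P+\Ot\big(\gamma\min(P,X^{3/4}P^{1/2})\big).
\end{equation}
Here $\eta(\c)=0$ if $\Delta\ne\square$. If $\Delta=\square$ the character is principal, we have $\eta(\c)\lesssim\gamma$, and the factor $X^{3/4}$ may be omitted. Let $\Dbad$ be the square-full part of $\Delta$. For $\c=\0$ only $q_2\mid(2\Dbad)^\infty$ occur, and the P\'olya--Vinogradov inequality yields
\begin{equation}\label{PV}
\sum_{q\le P}q^{-3}S_q(\0)\lesssim(\Dbad|\Delta|)^{1/2}\qquad(\Delta\ne\square).
\end{equation}
A factor $P^\ve$ is to be included in these estimates when $P$ exceeds a fixed power of $N$.

\subsection{The terms with $F^*(\c)\ne0$}

By \eqref{Jbound}, the sum of $(x,c)^{1/2}M(x,c)$ over $0<|c|\le Q^2$ is $\Ot(Pu)$, while the term $c=0$ equals $Q/u$. Moreover $Pu\lesssim Q/u$, and at least one $c_i$ is non-zero. Hence \eqref{generic} shows that $q\sim P$ contributes
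\[\lesssim P^{-1}\int Pu\,(Q/u)^3\,\d\theta\lesssim Q\]
to \eqref{delta}, the integral being over the range \eqref{ranges}. The sum over $\x$ is $\Ot(X^{9/2}Y)$.

\subsection{The term $\c=\0$}

Here $\prod J\ll|\Delta|^{-1/2}(Q/u)^4$ and $\gamma\le|\Delta|^{3/8}$. Partial summation gives
\[\sum_q\frac{S_q(\0)}{q^4}\Psi(q/P_\theta)=
\begin{cases}
\Sing(\x)+\Ot\big((\Dbad|\Delta|)^{1/2}\min(1,u^2/Q)\big),&\Delta\ne\square,\\
\eta(\0)\log P_\theta+\eta'+\Ot(\gamma uQ^{-1/2}),&\Delta=\square,
\end{cases}\]
where $\eta'$ depends only on $\x$, and $\Sing(\x),\eta'\lesssim\gamma$. After integration the two error terms become $\Ot(\Dbad^{1/2}Q)$ and $\Ot(Q^{3/2})$. We have
\[\sum_{|\x|\le X,\ \Delta\ne0}\Dbad^{1/2}\lesssim X^4\sum_{\substack{s\le X^4\\ s\text{ square-full}}}s^{-1/2}\lesssim X^4,\]
so that their total is $\Ot(X^4Q+X^2Q^{3/2})$.

In the main terms we replace $J$ by $J_0$. Since $\prod J-\prod J_0\ll|\Delta|^{-1/2}X^{1/2}(Q/u)^3$, this costs $\Ot(X^{1/2}Q\sum_\x|\Delta|^{-1/8})=\Ot(X^4Q)$. On rescaling $\theta$ by $Y_\x^2$ we obtain $\sigma_\infty(\x)\Sing(\x)Y_\x^2$ if $\Delta\ne\square$. Otherwise we obtain a linear combination of $Y_\x^2\log Y_\x$ and $Y_\x^2$.

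\subsection{The non-zero $\c$ with $F^*(\c)=0$}

Suppose that $|\c|=|c_1|$, and put $\Pi=\prod M(x_i,c_i)$. Lemma \ref{l:dual} bounds the sum of $\gamma\Pi$ over a dyadic range by a product of four factors. The first is
\begin{equation}\label{first}
X_1^{1/2}M(X_1,C_1)\le\min(Q/u,\,X^{1/2}Pu/C_1).
\end{equation}
Each of the next $k-1$ is at most $X^{1/2}Pu$, and any others are at most $X^{1/2}Q/u$. As $k\ge2$, it follows that
\begin{equation}\label{Pisum}
\sum_{\x,\c}\gamma\Pi\lesssim X^{3/2}PQ^3u^{-2},\qquad
\sum_{\x,\c}\gamma\Pi\Big(1+\frac{|\c|Y}P\Big)\lesssim X^{3/2}PQ^3.
\end{equation}
The function $q^{-1}\Psi(q/P_\theta)\prod J$ has derivative $O(P^{-2}\Pi(1+|\c|Y/P))$ for $q\sim P$. We use \eqref{qsum} to replace the sum over $q\sim P$ by $\eta(\c)$ times an integral. The two bounds in \eqref{qsum} and \eqref{Pisum} show that the total error is
\[\lesssim\min\big(X^{3/2}PQ,\,X^{9/4}Q^2P^{-1/2}\big).\]
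This sums to $\Ot(X^2Q^{5/3})=\Ot(X^{17/6}Y^{5/3})$ over all dyadic $P>0$.

When $\Delta\ne\square$ nothing remains. When $\Delta=\square$ we again replace $J$ by $J_0$. Changing one $M(x_i,c_i)$ to $1$ multiplies the first bound of \eqref{Pisum} by $u/Y$. (For $2\le i\le k$ one uses $C_i\le C_1$ and the second alternative in \eqref{first}.) The replacement therefore costs $\Ot(X^2Q)$. The same alternative and the decay of $\Psi$ let us drop the conditions \eqref{ranges} at no greater cost. We arrive at the absolutely convergent expression
\[\sum_{\c\ne\0,\ F^*(\c)=0}\eta(\c)\int_0^\infty\!\!\int_\RR\Psi(q/P_\theta)\prod_iJ_0(\theta x_i,c_i/q)\,\d\theta\,\frac{\d q}q.\]
The substitution $q=Y_\x q'$, $\theta=\theta'/Y_\x^2$ shows this to be a constant multiple of $Y_\x^2$. The resulting constants $a_\x,b_\x$ cannot depend on $X$, as one sees on letting $Y\to\infty$. This proves Theorem \ref{t:quad}.

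\section{A fourth moment on the minor arcs}\label{s:moment}

Let $\Maj(R;N)$ be the set of points $\kappa+\theta\in\RR/\ZZ$ with $\kappa^*(1+N|\theta|)^{1/2}\le R$, and let $\mnr(R;N)$ be its complement. The arcs belonging to different $\kappa$ are disjoint if $2R^4<N$. We write
\[\cM=X^2Y^2+X^4Y.\]
The following estimate is the heart of the paper.

\begin{theorem}\label{t:moment}
Let $\phi$ be a bump function, let $0<Y_1\le Y$, and let $|a_x|\le1$. For $t\in\RR$ put
\[S_t(\alpha)=\sum_{0<|x|\le X}\sum_{y\ge1}a_x\phi(y/Y_1)y^{it}e(\alpha xy^2).\]
Then for any $R>0$ we have
\[\int_{\mnr(R;N)}|S_t(\alpha)|^4\,\d\alpha\lesssim(1+|t|)\cM+X^3Y^2/R.\]
\end{theorem}

Until the last step of the proof we assume that $a_x$ is supported on square-free $x\sim X$.

\subsection{The Rankin--Selberg convolution}

Let $\vartheta(z)=\sum_{y\in\ZZ}e(y^2z)$. For $\Im\zeta>0$ Poisson summation gives
\begin{equation}\label{theta}
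\vartheta\Big(x\Big(\frac aq+\zeta\Big)\Big)=(-2ix\zeta)^{-1/2}\sum_{c\in\ZZ}\frac{G(ax,c;q)}q\,e\Big(\frac{-c^2}{4xq^2\zeta}\Big).
\end{equation}
For square-free $x_1,\dots,x_4\sim X$ let $\chi=(\frac{4\Delta}\cdot)$, and let $b(n)$ be the number of $\y\in\ZZ^4$ with
\[x_1y_1^2+x_2y_2^2=x_3y_3^2+x_4y_4^2=n.\]
In this section $S_q(\0)$ and $\Sing$ refer to the vector $(x_1,x_2,-x_3,-x_4)$.

\begin{lemma}\label{l:RS}
We have
\[\sum_{\Delta\ne\square}\Big|\sum_{k\ge1}\chi(k)\Big(\sum_{n\ge1}b(n)e^{-4\pi nk^2/N}-\frac{\pi N\Sing}{4k^2\Delta^{1/2}}\Big)\Big|\lesssim X^6,\]
the outer sum being over square-free $x_1,\dots,x_4\sim X$.
\end{lemma}

\begin{proof}
Put $D=4\operatorname{lcm}(x_1,\dots,x_4)$, so that $\chi$ is an even non-principal character modulo $D$. For $z=\alpha+iv$ let
\[\Theta(z)=v\,\vartheta(x_1z)\vartheta(x_2z)\overline{\vartheta(x_3z)\vartheta(x_4z)}.\]
This transforms under $\Gamma_0(D)$ with weight $0$ and character $\chi$; see \cite[Ch.~10]{Iw}. If $\delta\in\mathrm{SL}_2(\ZZ)$ has lower left entry $q=q_\delta>0$, then \eqref{theta} gives
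\[\Theta(\delta z)=v\sum_{\c\in\ZZ^4}\lambda_\delta(\c)\,e\Big(\frac z4\Big(\frac{c_1^2}{x_1}+\frac{c_2^2}{x_2}\Big)-\frac{\bar z}4\Big(\frac{c_3^2}{x_3}+\frac{c_4^2}{x_4}\Big)\Big).\]
Here $|\lambda_\delta(\c)|^2\le\prod(x_i,q)/x_i$, and $\lambda_\delta(\c)=0$ unless $(x_i,q)\mid c_i$ for all $i$. The Laplacian $v^2(\partial_\alpha^2+\partial_v^2)$ kills the term $\c=\0$. It therefore takes $\Theta$ to a function $\Theta'$ that decays exponentially at every cusp.

Define
\[E(z,s)=\sum_{D\mid q,\ d\in\ZZ}\frac{\chi(d)v^s}{|qz+d|^{2s}},\qquad
E^*(z,s)=\sum_{(q,d)\ne(0,0)}\frac{g(q)v^s}{|qz+d|^{2s}},\]
where $g(q)=\sum_{d\bmod D}\chi(d)e(dq/D)$. Since $\chi(0)=g(0)=0$, theta inversion in $(q,d)$ shows that
\[\pi^{-s}\Gamma(s)E(z,s)=D^{-2s}\pi^{s-1}\Gamma(1-s)E^*(z,1-s),\]
both sides being entire and bounded in vertical strips. We integrate against $\Theta'$ over a fundamental domain for $\Gamma_0(D)$ and unfold each side, using
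\[\int_0^\infty v^s\,\partial_v^2(ve^{-\lambda v})\,\d v=s(s-1)\Gamma(s)\lambda^{-s}.\]
Put $Z(s)=L(2s,\chi)\sum_{n\ge1}b(n)n^{-s}$. We find that $s(s-1)\Gamma(s)^2Z(s)$ is entire and bounded in vertical strips, and that for $\Re s<0$
\begin{equation}\label{FE}
Z(s)=4^s\pi^{4s-2}\frac{\Gamma(1-s)^2}{\Gamma(s)^2}D^{-2s}\sum_{k\ge1}\sum_{\c}\sum_\delta\frac{g(kq_\delta)\lambda_\delta(\c)}{(k^2\nu(\c))^{1-s}}.
\end{equation}
Here $\delta$ runs over $\Gamma_0(D)\backslash\mathrm{SL}_2(\ZZ)\cong\PP^1(\ZZ/D\ZZ)$, and $\c$ runs over the solutions of
\[\nu(\c):=\frac{c_1^2}{x_1}+\frac{c_2^2}{x_2}=\frac{c_3^2}{x_3}+\frac{c_4^2}{x_4}>0.\]

Write $x_i=h_iv_i$ and $c_i=h_iy_i$, where $h_i=(x_i,c_i)$. Then $c_i^2/x_i=h_iy_i^2/v_i$ in lowest terms, so that $v_1v_2v_3v_4$ is square-full. We estimate the sum over $\delta$ one prime at a time, the prime $2$ contributing $O(1)$. Let $p^e\,\|\,\Delta$ with $p$ odd and $e\ge1$. The local factor of $g(n)$ has modulus at most $p^{1/2}$ if $e$ is odd, and at most $(n,p)$ if $e$ is even. Thus the $p$ points of $\PP^1(\mathbb F_p)$ with $p\nmid q$ contribute at most $p$ if $e=1$, and at most $(k,p)$ if $e\ge2$. The point with $p\mid q$ contributes at most $p$. If $p\mid v_1v_2v_3v_4$ then $e\ge2$ and this last point does not contribute at all. Hence
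\[\sum_\delta|g(kq_\delta)\lambda_\delta(\c)|\lesssim kh_1h_2h_3h_4\le\frac{kX^4}{v_1v_2v_3v_4}.\]

Next we fix the $v_i$ and count pairs $\x,\c$ with $\nu(\c)\le H$. Suppose that exactly $j$ of the $c_i$ are non-zero, so that $2\le j\le4$. For these indices $h_i\le X/v_i$ and $0<y_i^2\le2Hv_i^2/X$. Lemma \ref{l:moments} implies that $\|S\|_j^j\lesssim X^{j-1}Y^2$. By H\"older's inequality the number of pairs is therefore
\[\ll_\ve(XH)^\ve X^{4-j}\prod_{c_i\ne0}\big(X^{j-2}Hv_i^{3-j}\big)^{1/j}\le(XH)^\ve X^2H(v_1v_2v_3v_4)^{1/2}.\]
The sum of $(v_1v_2v_3v_4)^{-1/2}$ over square-full products is $\Ot(1)$. Summing over dyadic $H\ge1/X$, we conclude from \eqref{FE} that
\begin{equation}\label{left}
\sum_{\Delta\ne\square}|Z(-\ve+it)|\ll_\ve X^{6+O(\ve)}(1+|t|)^3.
\end{equation}

Finally we have
\[\sum_{k,n\ge1}\chi(k)b(n)e^{-4\pi nk^2/N}=\frac1{2\pi i}\int_{(2)}\Gamma(s)Z(s)\Big(\frac N{4\pi}\Big)^s\d s.\]
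We move the contour to $\Re s=-\ve$, as the Phragm\'en--Lindel\"of principle allows. The only pole that we pass is at $s=1$, and it is at most simple. To identify its residue we fix $\x$ and let $N\to\infty$. The Hardy--Littlewood formula for a quaternary form of non-square determinant gives
\[\sum_nb(n)e^{-4\pi n/N}=\Sing\int_\RR\frac{\d\theta}{4\Delta^{1/2}|\theta+i/N|^2}+o(N)=\frac{\pi N\Sing}{4\Delta^{1/2}}+o(N).\]
(See \cite[Thm.~6]{HB96}. Alternatively, Gaussian weights satisfy \eqref{Jbound}, so that the argument of \S\ref{s:quad} applies.) The lemma now follows from \eqref{left}.
\end{proof}

\subsection{Long sums}

We now put $f(\alpha)=\sum_xa_x\vartheta(x(\alpha+i/N))$, and fix a small $\ve_0>0$.

\begin{lemma}\label{l:long}
If $Y\ge X^2$ and $R_1=Y^{1/2}N^{-\ve_0}$, then
\[\int_{\mnr(R_1;N)}|f(\alpha)|^4\,\d\alpha\lesssim N^{\ve_0}X^2Y^2.\]
\end{lemma}

\begin{proof}
For odd $k$ let $f_k$ and $A_k$ be defined like $f$ and $A$, but with coefficients $a_x(\frac xk)$ and with $N_k=N/k^2$ in place of $N$. Let $I_k\ge0$ be the sum of the squared moduli of the non-constant Fourier coefficients of $f_k^2$. Then $I_k\ge\|f_k\|_4^4-X^4$, and
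\[I_k=\sum_\x a_{x_1}a_{x_2}\overline{a_{x_3}a_{x_4}}\,\chi(k)\sum_{n\ge1}b(n)e^{-4\pi n/N_k}.\]
We sum over $k$. The vectors with $\Delta=\square$ contribute $\Ot(X^2Y^2)$, by \eqref{squares}, and to the others we apply Lemma \ref{l:RS}. By \eqref{PV} the singular series may be truncated at $q\le N^{20}$. The truncated series is $\Ot(X)$ for every $\x$, since $S_q(\0)\ll q^3X(q,x_1)^{1/2}(q,x_2)^{1/2}$. We may therefore restore the squares to the main term at a cost $\Ot(NX)$. This gives
\begin{equation}\label{allk}
\sum_kI_k=\sum_kM_k+\Ot(X^2Y^2),\qquad M_k=\frac{\pi N_k}4\sum_\kappa|A_k(\kappa)|^4,
\end{equation}
where $\kappa$ has denominator at most $N^{20}$.

Let $R_k=R_1k^{-1/2}$. On $\Maj(R_k;N_k)$ we have $q(1+N_k|\theta|)\le N^{-2\ve_0}Y/k$, and so the terms $c\ne0$ in \eqref{theta} are negligible. Thus
\begin{equation}\label{fmajor}
f_k(\kappa+\theta)=A_k(\kappa)\big(-2i(\theta+i/N_k)\big)^{-1/2}
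\end{equation}
there, up to a negligible error. The fourth power of the modulus of the last factor has integral $\pi N_k/4$ over $\RR$. By Lemma \ref{l:gauss} and dyadic subdivision,
\begin{align*}
M_k-\int_{\Maj(R_k;N_k)}|f_k|^4&\ll1+N_k\sum_\kappa|A_k(\kappa)|^4\min(1,\kappa^*/R_k)^2\\
&\lesssim N^{\ve_0}X^3(Y/k)^{3/2}+N_k.
\end{align*}
We use this for $k\le Y/X$. For larger $k$ we simply note that $I_k\ge0$ and $M_k\lesssim X^3Y^2/k^2$. We now discard the minor arcs for every $k>1$, by positivity. Then \eqref{allk} yields
\[\int_{\mnr(R_1;N)}|f|^4\lesssim X^2Y^2+N^{\ve_0}X^3Y^{3/2}+X^4Y,\]
which is enough since $Y\ge X^2$.
\end{proof}

\subsection{Shortening the sum}

It is convenient to express this result in terms of the coefficients
\[r(n)=\sum_{xy^2=n,\ y\in\ZZ}a_x,\qquad r_R(n)=n^{-1/2}\sum_{\kappa^*\le R}A(\kappa)e(-\kappa n).\]
Let $w$ be a bump function and put $\tau=1+|t|$. We record two simple facts.

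Firstly, the kernel $k(\alpha)=\sum_nn^{it}w(n/N)e(n\alpha)$ satisfies $\|k\|_2^2\ll N$ and $\|(1-e(\alpha))k\|_2^2\ll\tau^2/N$, whence $\|k\|_1\ll\tau^{1/2}$. The Fourier multiplier $n^{it}w(n/N)$ therefore has norm $O(\tau^{1/2})$ on $L^\infty$ and $O(1)$ on $L^2$. By interpolation its norm on $L^4$ is $O(\tau^{1/4})$.

Secondly, let $V_t(\theta)=\sum_nn^{-1/2+it}w(n/N)e(n\theta)$ with $\tau\le N^{1/2}$. Poisson summation and the derivative tests show that $V_t(\theta)\ll(N/\tau)^{1/2}$, and that $V_t(\theta)$ is negligible if $N\|\theta\|>\tau N^\ve$. The fractions with $\kappa^*\le R'$ are spaced at least $R'^{-4}$ apart. If $\mathcal K$ is any set of fractions with $R<\kappa^*\le R'\le N$, then H\"older's inequality and Lemma \ref{l:gauss} give
\begin{equation}\label{overlap}
\Big\|\sum_{\kappa\in\mathcal K}A(\kappa)V_t(\alpha-\kappa)\Big\|_4^4\lesssim\Big(1+\frac{\tau R'^4}N\Big)^3\frac N\tau\Big(\frac{X^2}R+1\Big).
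\end{equation}

\begin{lemma}\label{l:approx}
Let $Y\ge X$ and $\ve>0$. There exists $R_0\le Y^{1/2}$ such that
\[\Big\|\sum_n\big(r(n)-r_{R_0}(n)\big)w(n/N)e(n\alpha)\Big\|_4^4\ll_\ve N^\ve\cM.\]
\end{lemma}

\begin{proof}
We may suppose that $N$ is large. We take $\ve_0$ small in terms of $\ve$, and absorb factors $N^{O(\ve_0)}$ into the symbol $\lesssim$.

Assume first that $Y\ge X^2$, and take $R_0=R_1N^{-\ve_0}$. Let $\omega$ be a smooth function supported in $[-\frac12,\frac12]$ and equal to $1$ near $0$. Define $f_0$ on $\RR/\ZZ$ by
\[f_0(\kappa+\theta)=A(\kappa)\big(-2i(\theta+i/N)\big)^{-1/2}\omega\big(N\theta(\kappa^*/R_1)^2\big)\]
on the arcs of $\Maj(R_1;N)$ with $\kappa^*\le R_0$, and by $f_0=0$ elsewhere. By \eqref{fmajor}, the difference $f-f_0$ on $\Maj(R_1;N)$ is negligible unless $\kappa^*u\gg R_0$. Lemmas \ref{l:gauss} and \ref{l:long} therefore give
\[\|f-f_0\|_4^4\lesssim X^2Y^2+NX^2/R_0\lesssim X^2Y^2.\]
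For $n\asymp N$ the $n$th Fourier coefficient of $f_0$ is $r_{R_0}(n)e^{-2\pi n/N}$, with a negligible error. Indeed repeated integration by parts removes the factor $\omega$, and $(-2i\zeta)^{-1/2}=\int_0^\infty\xi^{-1/2}e(\zeta\xi)\,\d\xi$. The result follows on applying the multiplier $w(n/N)e^{2\pi n/N}$.

Now let $X\le Y<X^2$, and put $K=X^2/Y$. We apply the first case with $Y$ replaced by $X^2$, and write $R'=X^{1-10\ve_0}$ for the resulting value of $R_0$. This gives a function $h$ with $\|h\|_4^4\lesssim X^6$. For a suitable choice of bump function its Fourier coefficients are $\widehat h(n)=r(n)-r_{R'}(n)$ whenever $w(n/(p^2N))\ne0$ for some prime $p\in(K,2K]$. Consider the operators
\[E_ph(\alpha)=\sum_{p^2\mid n}\widehat h(n)\,w\Big(\frac n{p^2N}\Big)e(n\alpha).\]
Each is bounded on $L^\infty$. Moreover $\sum_p\|E_ph\|_2^2\ll\|h\|_2^2\log N$ for arbitrary $h\in L^2$, since each $n$ occurs for $O(\log N)$ primes. By the Riesz--Thorin theorem $\sum_p\|E_ph\|_4^4\lesssim\|h\|_4^4$. Hence there is a prime $p$ for which
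\begin{equation}\label{goodp}
\Big\|\sum_n\big(r(p^2n)-r_{R'}(p^2n)\big)w(n/N)e(n\alpha)\Big\|_4^4\lesssim X^6/K=X^4Y.
\end{equation}

As $x$ is square-free we have $r(p^2n)=r(n)$. For the same reason
\[\sum_{p^2\kappa'=\kappa}A(\kappa')=pA(\kappa),\]
as one sees on regarding $q^{-1}G(ax,0;q)$ as the mean value of $e(\kappa xy^2)$ over $y\in\ZZ$. If $p\nmid\kappa^*$, exactly one $\kappa'$ in this sum has $\kappa'^*=\kappa^*$, and it satisfies $A(\kappa')=A(\kappa)$. In all other cases $\kappa'^*=p\kappa^*$. It follows that
\[r_{R'}(p^2n)=r_{R'/p}(n)+\frac1{pn^{1/2}}\sum_{\substack{R'/p<\kappa^*\le R'\\p\nmid\kappa^*}}A(\kappa)e(-\kappa n).\]
Since $R'^4/N\le K^2/X\le K$, the estimate \eqref{overlap} shows that the last term contributes $\Ot(K^{-4}\cdot K^3\cdot NXK)=\Ot(X^2Y^2)$ to the fourth moment in \eqref{goodp}. We may therefore take $R_0=R'/p\le Y/X\le Y^{1/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{t:moment}}

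We first show that
\begin{equation}\label{sqfree}
\int_{\mnr(R;N)}\Big|\sum_nr(n)n^{it}w(n/N)e(n\alpha)\Big|^4\d\alpha\lesssim\tau\cM+X^2N/R.
\end{equation}
If $Y<X$ or $\tau>X$ this follows from Lemma \ref{l:moments}. Otherwise Lemma \ref{l:approx} and our multiplier bound allow us to replace $r$ by $r_{R_0}$ at a cost $\Ot(\tau\cM)$. The sum then becomes $\sum_{\kappa^*\le R_0}A(\kappa)V_t(\alpha-\kappa)$. On $\mnr(R;N)$ the terms with $\kappa^*\le R\tau^{-1/2}N^{-\ve}$ are negligible. Since $\tau R_0^4\le N$, we obtain \eqref{sqfree} from \eqref{overlap}.

For general coefficients we may assume that $x>0$, by symmetry. Write $x=s^2x'$, where $x'\sim X_1\le X/s^2$ is square-free, and put $N_1=X_1Y_1^2\le N/s^2$. For a suitable $w$ we may insert a redundant factor $w(x'y^2/N_1)$. We then remove $\phi$ by Mellin inversion, and use the identity $y^{it}=(x'y^2)^{it/2}x'^{-it/2}$. This produces sums of the type in \eqref{sqfree}, with parameters $X_1,Y_1$, evaluated at $s^2\alpha$.

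If $\alpha\in\mnr(R;N)$ then $s^2\alpha\in\mnr(R\sqrt{N_1/N};N_1)$. Indeed $s^2\alpha=\kappa+\theta$ implies that $\alpha=\kappa'+\theta/s^2$ with $\kappa'^*\le s\kappa^*$, and $s^2+N|\theta|\le(N/N_1)(1+N_1|\theta|)$. The fourth moment for given $s$ and $X_1$ is therefore
\[\lesssim\tau s^{-4}\cM+X_1^2(NN_1)^{1/2}/R\le s^{-4}(\tau\cM+X^2N/R).\]
Minkowski's inequality over $s$ and $X_1$ completes the proof.

\section{The fibration into planes}\label{s:planes}

For $\y\ne\0$ let $m(\y;L)$ count the $\x\in\ZZ^4$ with $|\x|\le L$, $\Delta\ne\square$ and $F(\x;\y)=0$. Put
\[\varrho_\infty(\y)=\int_\RR\int_{[-1,1]^4}e(\theta F(\x;\y))\,\d\x\,\d\theta\ll|\y|^{-2}.\]
We set $\varrho(\y)=\gcd(\y)^2\varrho_\infty(\y)$ if $\y$ has at least two non-zero components. Otherwise $m(\y;L)=0$, and we set $\varrho(\y)=0$.

\begin{theorem}\label{t:planes}
Let $1\le Y\le B^{7/24}$ and $X=2(B/Y^2)^{1/3}$. For any function $L:\mathbb N\to[1,X]$ we have
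\[\sum_{|\y|\sim Y}m(\y;L(|\y|))=\sum_{|\y|\sim Y}\varrho(\y)L(|\y|)^3+O_\ve(B^{11/12+\ve}).\]
\end{theorem}

We have $X^2Y^2\ll B^{31/36}$, and so \eqref{squares} allows us to replace the condition $\Delta\ne\square$ by $\Delta\ne0$.

\subsection{Small $\y$}

Suppose that $Y\le B^{3/16}$, and that $\y$ has at least two non-zero components. The solutions $\x$ form a lattice of rank $3$, with successive minima $\lambda_1\le\lambda_2\le\lambda_3$, say. As in \cite[\S3]{BHB}, it has
\[\varrho(\y)L^3+O\big((1+X/\lambda_1)(1+X/\lambda_2)\big)\]
points with $|\x|\le L\le X$. Those with $\Delta=0$ lie in four sublattices of rank $2$, and are covered by the same error term. Put $X'=Y^{2/3}\le X$. The error is at most $O((X/X')^2)$ times the number of lattice points with $|\x|\le X'$. By Lemma \ref{l:moments}, its sum over $\y$ is
\[\ll\frac{X^2}{X'^2}\Big\|\sum_{|x|\le X'}\sum_{|y|\le Y}e(\alpha xy^2)\Big\|_4^4\lesssim X^2Y^{8/3}\ll B^{2/3}Y^{4/3}\le B^{11/12}.\]

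From now on we assume that $Y>B^{3/16}$, so that $X^3Y^{3/2}\ll B^{29/32}$. Vectors $\y$ with a zero component contribute $\Ot(X^3Y^{3/2})$ to the left hand side in Theorem \ref{t:planes}, by Lemma \ref{l:moments}, and $\Ot(X^3Y)$ to the right hand side. The other solutions are counted by $\int_0^1\mathcal G(\alpha)\,\d\alpha$, where
\[\mathcal G(\alpha)=\sum_{n\sim Y}\big(S(L(n),n)^4-S(L(n),n-1)^4\big),\qquad
S(L,n)=\sum_{\substack{0<|x|\le L\\0<|y|\le n}}e(\alpha xy^2).\]
We take $R=\frac12\min(X,Y^{1/2})$, and write $\Maj=\Maj(R;N)$ and $\mnr=\mnr(R;N)$. Note that
\begin{equation}\label{Rsize}
X^3Y^2/R\ll X^2Y^2+X^3Y^{3/2}\ll\min(\cM,B^{11/12}).
\end{equation}

\subsection{The major arcs}

Let $\alpha=\kappa+\theta\in\Maj$ with $\kappa=a/q$, so that $q(1+N|\theta|)\le Y$. For $1\le y\le Y$ choose $m=m(y)\equiv ay^2\bmod q$ such that $\|\alpha y^2\|=|m/q+\theta y^2|$. We claim that
\begin{equation}\label{mnonzero}
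\sum_{y\le Y,\ m(y)\ne0}\min(X,\|\alpha y^2\|^{-1})\lesssim Y.
\end{equation}
We have $m\ll Y$, and each $m\ne0$ confines $y$ to $\Ot((m,q)^{1/2})$ classes modulo $q$. In any one class, the $y$ with $|\theta|y^2\le|m|/(2q)$ contribute $O(Y/|m|)$. Other values of $y$ exist only if $|m|\le2Y/X$. For these the numbers $\theta y^2$ are spaced at least $|m|/Y$ apart, so that they contribute $\Ot(X+Y/|m|)$. The claim follows on summing over $m$.

Let $v_L(\beta)=\int_{-L}^Le(\beta x)\,\d x$. By \eqref{mnonzero} we may replace $\sum_{0<|x|\le L}e(\alpha xy^2)$ by $v_L(\theta y^2)$ if $\kappa^*\mid y$, and by $0$ otherwise. The errors are bounded uniformly in $L\le X$, and their sum over $y$ is $\Ot(Y)$. Moreover
\[\sum_{y\le Y,\ \kappa^*\mid y}\min\Big(X,\frac1{|\theta|y^2}\Big)\ll\mu:=\frac{XY}{\kappa^*u},\]
and $\mu\ge Y$ on $\Maj$. Hence
\[\mathcal G(\alpha)=\sum_{|\y|\sim Y,\ \kappa^*\mid\y}\ \prod_iv_{L(|\y|)}(\theta y_i^2)+\Ot(Y\mu^3),\]
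where all $y_i$ are non-zero. The error term has integral $\Ot(X^2Y^2)$ over $\Maj$. Extending the main term to all $\kappa\in\QQ/\ZZ$ and $\theta\in\RR$ costs
\[\ll\sum_\kappa\int_{\kappa^*u>R}\mu^4\,\d\theta\ll X^3Y^2\sum_{r\ge1}r^{-2}\min(1,r/R)^2\ll X^3Y^2/R.\]
There are exactly $\gcd(\y)^2$ fractions with $\kappa^*\mid\y$. In view of \eqref{Rsize}, the major arcs therefore supply the main term of Theorem \ref{t:planes} with an acceptable error.

\subsection{The minor arcs when $Y\le X^{3/2}$}

We shall use the Fej\'er kernel, through the inequality
\begin{equation}\label{fejer}
\min(X,\|\beta\|^{-1})\ll\sum_{H=2^j\le X}\ \sum_{|x|<H}\Big(1-\frac{|x|}H\Big)e(\beta x),
\end{equation}
in which each inner sum is non-negative. Put
\[U(X,Y)=\sum_{1\le y\le Y}\min(X,\|\alpha y^2\|^{-1}),\qquad\Sigma=\max_{L\le X,\ n\le Y}|S(L,n)|.\]
With $U=U(X,Y)$ we have $\Sigma\ll U$ and $\mathcal G\ll U\Sigma^3\ll U^2\Sigma^2$.

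To control the large values of $U$ we multiply $y$ by small integers, an idea suggested by Zaharescu's work \cite{Zah} on $\alpha n^2$ modulo $1$. Let $K=(X^3/Y^2)^{1/7}$. Since $\|\alpha(ky)^2\|\le K^2\|\alpha y^2\|$ for $k\le K$, the divisor estimate gives $U\lesssim K\,U(X/K^2,KY)$. We apply \eqref{fejer}, with smooth dyadic majorants in $y$, and separate the terms $x=0$. This yields
\[U\lesssim K^2Y+K\sum|S_0(\alpha)|,\]
where there are $\Ot(1)$ sums $S_0$ of the type in Theorem \ref{t:moment}, with parameters $X/K^2$ and $KY$. These parameters have the same value of $N$. Where the first term dominates we use the bound $\|\Sigma\|_2^2\lesssim XY$ from Lemma \ref{l:moments}, and elsewhere we use $\Sigma\ll U$. Thus
\begin{align*}
\int_\mnr|\mathcal G|&\lesssim K^4XY^3+K^2X^2Y^2+K^{-3}X^4Y+X^3Y^2/R\\
&\ll X^{19/7}Y^{13/7}+X^3Y^{3/2}.
\end{align*}
The first term is $O(B^{19/21}Y^{1/21})$, which is $O(B^{11/12})$ since $Y\ll B^{1/4}$.

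\subsection{The minor arcs when $Y>X^{3/2}$}

Here the sharp cut-off in $y$ requires more care. Let $K_0\ge1$ be a power of $2$ with $K_0^3\asymp XY^3/\cM$. We shall prove that
\begin{equation}\label{target}
\int_\mnr|\mathcal G|\lesssim K_0\cM\ll X^3Y^{5/3}+X^{5/3}Y^{7/3}.
\end{equation}
The right hand side is $O(BY^{-1/3}+B^{5/9}Y^{11/9})$. As $B^{1/4}\ll Y\le B^{7/24}$, this will complete the proof of Theorem \ref{t:planes}.

We begin with the smooth sums
\begin{equation}\label{Tdef}
T(\lambda)=\sum_{0<|x|\le X}\sum_{y\ge1}a_x\phi(y/Y_1)\,\psi\big(K'(\log y-\lambda)+j\big)e(\alpha xy^2),
\end{equation}
where now $\psi\in C_c^\infty(\RR)$ is fixed, $K'\ge1$ and $j\in\RR$. Fourier inversion in $\psi$, followed by the inequalities of Hausdorff--Young and H\"older, gives
\[\int_\RR|T(\lambda)|^4\,\d\lambda\ll K'^{-2}\int_\RR(1+|t|/K')^{-3}|S_t(\alpha)|^4\,\d t.\]
By Theorem \ref{t:moment} and \eqref{Rsize}, the integral of this over $\mnr$ is $\Ot(\cM)$. The same applies to $T'/K'$. Let $K'\le K\le K_0$, and divide $(Y/2,Y]$ into $K$ equal intervals $I$. Write $\|T\|_I$ for the supremum plus the total variation of $T$ on $\log I$. Then $\sum_I\|T\|_I^4\ll K\int(|T|^4+|T'/K|^4)\,\d\lambda$, whence
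\begin{equation}\label{smoothpieces}
\sum_I\int_\mnr\|T\|_I^4\lesssim K\cM.
\end{equation}

Let $I^+$ be the set of $y$ with $|\log(y/n)|\le1/K$ for some $n\in I$, and put $U_I=\sum_{y\in I^+}\min(X,\|\alpha y^2\|^{-1})$. By \eqref{fejer} we have $U_I\lesssim Y/K+\sum\|T\|_I$, for $\Ot(1)$ sums \eqref{Tdef} with $K'=K$ that do not depend on $I$. Suppose that $\Sigma_I$ are functions of $\alpha$ with
\begin{equation}\label{SigmaI}
0\le\Sigma_I\ll U_I,\qquad\|\Sigma_I\|_2^2\lesssim XY/K.
\end{equation}
Arguing as in the previous subsection, we deduce that
\begin{equation}\label{roughpieces}
\sum_I\int_\mnr\Sigma_I^4\ll\sum_I\int_\mnr U_I^2\Sigma_I^2\lesssim\frac{XY^3}{K^2}+K\cM\ll\frac{K_0^3\cM}{K^2}.
\end{equation}

We now write $d(n)=S(L(n),n)-S(L(n),n-1)$, so that
\[\mathcal G=\sum_{i=0}^3\sum_{n\sim Y}d(n)\,S(L(n),n)^iS(L(n),n-1)^{3-i}.\]
Fix a smooth non-increasing function $\sigma$, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$, and let $\ell=\log(y/n)$. In each of the three factors $S$ we decompose the characteristic function of $y\le n$, or of $y\le n-1$, as
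\[\sum_{0\le j\ll\log 2Y}\big(\sigma(\ell+j)-\sigma(\ell+j+1)\big)+\sum_{K'=2,4,\dots,K_0}\big(\sigma(K'\ell)-\sigma(K'\ell/2)\big)+\omega_n(y).\]
The remainder $\omega_n$ has bounded variation and is supported on $|\ell|\le1/K_0$. We call it the rough piece, and give it the scale $K_0$. The other pieces are smooth, with scales $1$ and $K'$ respectively.

In every factor carrying a smooth piece we detect the condition $|x|\le L(n)$ by the integral $\int_0^1e(\beta x)\sum_{|h|\le L(n)}e(\beta h)\,\d\beta$. The sum over $h$ is $O(\min(X,\|\beta\|^{-1}))$, uniformly in $n$. At the cost of a factor $\Ot(1)$, we are thus reduced to sums
\begin{equation}\label{reduced}
\sum_{n\sim Y}b_nd(n)F_1(n)F_2(n)F_3(n),
\end{equation}
where $|b_n|\le1$ is independent of $\alpha$. Each $F_i(n)$ is either of the form $T(\log n)$, or is the rough sum $\sum_{0<|x|\le L(n)}\sum_y\omega_n(y)e(\alpha xy^2)$. Let $K$ be the largest of the three scales.

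If all the $F_i$ are smooth we put $\Sigma_I=\max_{I'}|\sum_{n\in I'}b_nd(n)|$, the maximum being over intervals $I'\subset I$. This satisfies \eqref{SigmaI}, by Lemma \ref{l:moments}. Partial summation bounds \eqref{reduced} by $\sum_I\Sigma_I\prod_i\|T_i\|_I$. By H\"older's inequality, \eqref{smoothpieces} and \eqref{roughpieces}, the integral of this over $\mnr$ is
\[\lesssim(K_0^3K^{-2}\cM)^{1/4}(K\cM)^{3/4}\le K_0\cM.\]

If some $F_i$ is rough then $K=K_0$, and we put
\[\Sigma_I=\max_{L\le X,\ I'\subset I^+}\Big|\sum_{0<|x|\le L}\sum_{y\in I'}e(\alpha xy^2)\Big|.\]
This also satisfies \eqref{SigmaI}. Each rough factor is $O(\Sigma_I)$ for $n\in I$, and $\sum_{n\in I}|d(n)|\ll U_I$. Hence $I$ contributes to \eqref{reduced} at most a constant times $U_I\Sigma_I$, multiplied by two further factors, each of the form $\Sigma_I$ or $\|T\|_I$. H\"older's inequality again gives the bound $\Ot(K_0\cM)$, and \eqref{target} follows.

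\section{Joining the two fibrations}\label{s:final}

\subsection{The sums of densities}

Put $C=\tau_\infty\zeta(2)/\zeta(4)$. We need the following pair of asymptotic formulae.

\begin{lemma}\label{l:sums}
We have
\[\sum_{0<|\y|\le Y}\varrho(\y)=CY^2+O(Y\log2Y)\]
and
\[\sum_{|\x|\le X,\ \Delta\ne\square}\sigma_\infty(\x)\Sing(\x)=CX^3+O_\ve(X^{12/5+\ve}).\]
\end{lemma}

\begin{proof}
If $|\y|=|y_4|$ then $y_4^2\varrho_\infty(\y)$ is the volume of the set of $(x_1,x_2,x_3)\in[-1,1]^3$ with $|x_1y_1^2+x_2y_2^2+x_3y_3^2|\le y_4^2$. Thus $\varrho_\infty$ is homogeneous of degree $-2$, and is Lipschitz on $|\y|=1$. Its integral over $[-1,1]^4$ is $\tau_\infty$, by \cite[Lemma 4.14]{BHB}. Comparison with an integral now gives $\sum_{0<|\y|\le Y}\varrho_\infty(\y)=\tau_\infty Y^2+O(Y)$. We write $\gcd(\y)^2=\sum_{r\mid\y}J_2(r)$, where Jordan's function satisfies $J_2(r)\le r^2$ and $\sum J_2(r)r^{-4}=\zeta(2)/\zeta(4)$. The first formula follows, since the coordinate axes contribute $O(Y)$.

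For the second we count the points in one box in two ways, as in the hyperbola method of Blomer and Br\"udern \cite{BB}. Let $X_0=B^{5/36}$ and $Y_0=B^{7/24}$, so that $X_0^3Y_0^2=B$. Let $N_0$ be the number of integer solutions with $|\x|\le X_0$, $0<|\y|\le Y_0$ and $\Delta\ne\square$. Theorem \ref{t:planes} and the first formula give
\begin{equation}\label{box}
N_0=CB+O_\ve(B^{11/12+\ve}).
\end{equation}
Theorem \ref{t:quad} gives $N_0=Y_0^2\sum_{|\x|\le X_0}\sigma_\infty(\x)\Sing(\x)+O_\ve(B^{11/12+\ve})$. We compare these, with $B=X^{36/5}$.
\end{proof}

By partial summation there are constants $\gamma_1,\gamma_2$ such that
\begin{equation}\label{gammas}
\begin{split}
\sum_{|\x|\le X,\ \Delta\ne\square}\frac{\sigma_\infty(\x)\Sing(\x)}{|\x|^3}&=3C\log X+\gamma_1+O_\ve(X^{-3/5+\ve}),\\
\sum_{0<|\y|\le Y}\frac{\varrho(\y)}{|\y|^2}&=2C\log Y+\gamma_2+O_\ve(Y^{-1+\ve}).
\end{split}
\end{equation}

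\subsection{Proof of Theorem \ref{t:main}}

Let $\mathcal N(B)$ count all integer solutions with $\Delta\ne\square$ and $0<|\x|^3|\y|^2\le B$. Each of them has $|\x|\le X_0$ or $|\y|\le Y_0$, and $N_0$ of them have both. For $|\x|\sim X\le X_0$ we apply Theorem \ref{t:quad} with $Y_\x=(B/|\x|^3)^{1/2}$. The error is
\begin{equation}\label{quaderror}
\ll_\ve B^\ve\big(B^{1/2}X^3+B^{5/6}X^{1/3}\big)\ll B^{11/12+\ve}.
\end{equation}
For $|\y|\sim Y\le Y_0$ we apply Theorem \ref{t:planes} with $L(n)=(B/n^2)^{1/3}$. In view of \eqref{box} and \eqref{gammas}, we obtain
\[\mathcal N(B)=CB\log B+(\gamma_1+\gamma_2-C)B+O_\ve(B^{11/12+\ve}).\]
For small $\ve$ this also holds, trivially, when $0<B<1$. Since
\[N(\Omega,B)=\frac14\sum_{d,e\ge1}\mu(d)\mu(e)\,\mathcal N\Big(\frac B{d^3e^2}\Big),\]
Theorem \ref{t:main} follows, with $c=C/(4\zeta(2)\zeta(3))=\tau_\infty/(4\zeta(3)\zeta(4))$ and
\begin{equation}\label{c1}
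c_1=\frac{\gamma_1+\gamma_2}{4\zeta(2)\zeta(3)}-c\Big(1+2\frac{\zeta'(2)}{\zeta(2)}+3\frac{\zeta'(3)}{\zeta(3)}\Big).
\end{equation}

\subsection{Proof of Theorem \ref{t:open}}

It remains to count the solutions for which $\Delta$ is a non-zero square, and all sums below are over such $\x$. We compare Theorem \ref{t:quad} with \eqref{squares}, taking $Y_\x=X^{20}$ and then $Y_\x=2X^{20}$. This shows that
\[\sum_{|\x|\le X}(|a_\x|+|b_\x|)\ll_\ve X^{2+\ve}.\]
By \eqref{squares}, the solutions with $|\x|>X_0$ number $O_\ve(B^{1+\ve}/X_0)$. For the others we use Theorem \ref{t:quad} and \eqref{quaderror}. The total number of integer solutions with $0<|\x|^3|\y|^2\le B$ is therefore
\[B\sum_\x\frac1{|\x|^3}\Big(\frac{a_\x}2\log\frac B{|\x|^3}+b_\x\Big)+O_\ve(B^{11/12+\ve}),\]
where the series has been extended to infinity and is absolutely convergent. We apply M\"obius inversion as before. As $a_\x$ is unchanged when $\x$ is scaled, the coefficient of $B\log B$ becomes
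\[\sum_{x\in\PP^3(\QQ)}\frac{a_\x}{4\zeta(2)|\x|^3},\]
with $\x$ a primitive representative of $x$. By Theorem \ref{t:quad} the summand is the leading constant for the fibre over $x$. It equals $c_x>0$ if the fibre is split, as it is for $\x=(1,1,-1,-1)$, and it vanishes if the fibre has no rational points. This completes the proof.

\end{document}
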